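\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\rel}{t_{\mathrm{rel}}}
\newcommand{\mix}{t_{\mathrm{mix}}}
\newcommand{\tab}{t_{\mathrm{ab}}}

\begin{document}

\title{Cutoff for all conjugacy class walks on finite groups}
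\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finite group generated by a conjugacy class $C$. We prove that the random walk with steps uniform in $C$ has total variation cutoff whenever its mixing time diverges. Its distance from the uniform law on the appropriate coset of $[G,G]$ falls from near $1$ to near $0$ within $O(\rel)$ steps, and $\rel=O(\mix/\log\mix)$. The constants do not depend on $G$ or $C$, and random transpositions attain both bounds.

We also consider general conjugation invariant walks in which each class is used a diverging number of times before mixing. For these we show that cutoff is equivalent to Peres' product condition, and that this condition can fail only because of the abelianization of $G$.
\end{abstract}

\section{Introduction}

The cutoff phenomenon was first observed in a random walk generated by a conjugacy class: Diaconis and Shahshahani \cite{DS} showed that a product of random transpositions in $S_n$ becomes uniform abruptly, after $\frac12 n\log n$ steps. Aldous and Diaconis \cite{AD} asked for general conditions which force this behavior. Diaconis \cite{D96} suggested that symmetry is responsible for it. Peres \cite{P04} proposed that, within natural families, it should occur exactly when the relaxation time is negligible compared to the mixing time. Basu, Hermon and Peres \cite{BHP} characterized cutoff for reversible chains through hitting times, and deduced Peres' criterion for trees.

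Conjugacy class walks have nevertheless been treated one family at a time, usually by computing the mixing time. In this paper we show that all of them have cutoff, on every finite group. The proof does not locate the mixing time, and it uses neither character tables nor the classification of finite simple groups.

Throughout, $G$ is a finite group and $\mu$ is a \emph{\textbf{central}} probability measure on $G$, meaning that $\mu$ is constant on conjugacy classes. We assume that its support $S$ generates $G$ and has at least two elements. Let $\xi_1,\xi_2,\ldots$ be independent with law $\mu$, let $X_t:=\xi_1\cdots\xi_t$, and let $\mu_t$ be the law of $X_t$. If $S$ is a single conjugacy class, we call $(X_t)$ a \emph{\textbf{class walk}}.

The walk may be periodic. Let $H$ be the subgroup generated by $\{a^{-1}b:a,b\in S\}$. It is normal, and $G/H$ is cyclic, generated by the common image of the elements of $S$. Thus $X_t$ lies in a deterministic coset of $H$, and we write $\pi_t$ for the uniform law on that coset. For a class walk $H=[G,G]$. If $G$ is perfect, or if $S$ contains the identity $e$, then $H=G$. Set
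\[
d(t):=\|\mu_t-\pi_t\|_{\mathrm{TV}},\qquad \mix(\epsilon):=\min\{t:d(t)\le\epsilon\},\qquad \mix:=\mix(1/4).
\]
For $0<\epsilon<1/2$, the \emph{\textbf{window}} is $w(\epsilon):=\mix(\epsilon)-\mix(1-\epsilon)$. A sequence of walks with $\mix\to\infty$ has \emph{\textbf{cutoff}} if $w(\epsilon)=o(\mix)$ for each such $\epsilon$. We omit the index of the sequence from the notation.

For an irreducible character $\chi$ put $\hat\mu(\chi):=\sum_g\mu(g)\chi(g)/\chi(e)$. Let $\lambda<1$ be the maximum of $|\hat\mu(\chi)|$ over those $\chi$ whose kernel does not contain $H$. The \emph{\textbf{relaxation time}} is $\rel:=(1-\lambda)^{-1}$. We have the usual bounds
\begin{equation}\label{eq:standard}
(\rel-1)\log\frac1{2\epsilon}\le\mix(\epsilon)\le\lceil\log_2(1/\epsilon)\rceil\,\mix .
\end{equation}
The first follows from $\lambda^t\le 2d(t)$, and the second from $\mu_{s+t}-\pi_{s+t}=(\mu_s-\pi_s)*(\mu_t-\pi_t)$ (cf.~\cite{LP}, Chapters 12 and 4). The \emph{\textbf{product condition}} is the requirement that $\rel=o(\mix)$. The first bound in \eqref{eq:standard} gives the following.

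\begin{fact}\label{fact:necessary}
Cutoff implies the product condition.
\end{fact}

The converse is false for general central measures, by an example of Pak (\cite{LP}, Chapter 18). Our main theorem says that for class walks the converse is true, and that the product condition itself holds automatically.

\begin{maintheorem}\label{thm:class}
There is an absolute constant $K$ such that every class walk on every finite group satisfies
\begin{equation}\label{eq:window}
w(\epsilon)\le\big\lceil 12\,\rel\log(1/\epsilon)\big\rceil\quad\text{for all }0<\epsilon<1/2,
\end{equation}
and
\begin{equation}\label{eq:automatic}
\rel\le\frac{K\,\mix}{\log(1+\mix)}.
\end{equation}
In particular, every sequence of class walks with $\mix\to\infty$ has cutoff.
\end{maintheorem}

Neither bound can be improved by more than a constant factor. For transpositions in $S_n$, both $\rel$ and the window are of order $n$, while $\mix$ is of order $n\log n$ (see \cite{DS,T20}, where the walk is given holding probability $1/n$).

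We next allow several classes. Let $\mu_*$ be the smallest value of $\mu(C)$ over conjugacy classes $C\subset S$. This is the mass of a whole class, so $\mu_*=1$ for a class walk. Define $\tab$ in the same way as $\rel$, but using only characters of degree one, with $\tab:=1$ if none of them is nontrivial on $H$. It is the relaxation time of the projected walk on $G/[G,G]$.

\begin{maintheorem}\label{thm:central}
Consider a sequence of central measures on finite groups with $\mu_*\mix\to\infty$. The following are equivalent:
\begin{itemize}
\item[1)] The sequence has cutoff.
\item[2)] $\rel=o(\mix)$.
\item[3)] $\tab=o(\mix)$.
\end{itemize}
In particular, if the groups are perfect, then cutoff holds.
\end{maintheorem}

\begin{remark}
The lazy version of a class walk has $\mu_*=1/2$. Its projection to the cyclic group $G/[G,G]$, of order $q$ say, has relaxation time of order $q^2$. So a sequence of lazy class walks with $\mix\to\infty$ has cutoff iff $q^2=o(\mix)$.
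\end{remark}

\begin{remark}
In Theorem \ref{thm:central} it is not enough that $\mu_*\mix$ be bounded away from $0$, even for three classes in $S_n$ (Example \ref{ex:rare}). In Theorem \ref{thm:class} the conjugacy class cannot be replaced by an orbit of a group of automorphisms, even in an abelian group (Example \ref{ex:outer}).
\end{remark}

Theorem \ref{thm:central} follows from two quantitative statements. The first of them also gives \eqref{eq:automatic}.

\begin{proposition}\label{prop:lower}
Let $\tau:=\max\{1/\mu_*,\tab\}$. Then
\begin{equation}\label{eq:lower}
\mix\ge\frac{\rel}{8}\log\frac{\rel}{1024\,\tau}.
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:window}
For each $0<\epsilon<1/2$ there is a constant $K_\epsilon$, depending only on $\epsilon$, such that
\begin{equation}\label{eq:window2}
w(\epsilon)\le K_\epsilon\sqrt{\mix\,(\rel+1/\mu_*)}.
\end{equation}
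\end{proposition}

Finally, the class may change from one step to the next in an arbitrary way.

\begin{maintheorem}\label{thm:products}
Let $C_1,C_2,\ldots$ be conjugacy classes of a finite group $G$, and let $\gamma\in(0,1]$. Suppose that $|\chi(C_i)|\le(1-\gamma)\chi(e)$ for all $i$ and all nontrivial irreducible characters $\chi$. Let the $\xi_i$ be independent and uniform in $C_i$, and let $d(t)$ be the total variation distance of $\xi_1\cdots\xi_t$ from the uniform law on $G$. Then
\[
w(\epsilon)\le 1+20(\epsilon\gamma)^{-2}\quad\text{for all }0<\epsilon<1/2 .
\]
\end{maintheorem}

By Gluck's bound \cite{Gl}, the hypothesis holds with an absolute constant $\gamma>0$ for all nontrivial classes in all finite simple groups of Lie type. In these groups, therefore, any product of nontrivial classes passes from distance $1-\epsilon$ to distance $\epsilon$ within a number of factors depending only on $\epsilon$.

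\subsection{Related work}

In $S_n$, the theorem of \cite{DS} was extended to $k$-cycles by Berestycki, Schramm and Zeitouni \cite{BSZ} and by Hough \cite{Ho}, and to classes of support $o(n)$ by Berestycki and \c{S}eng\"ul \cite{BS}. See Olesker-Taylor, Teyssier and Th\'evenin \cite{OTT} for further classes. Hildebrand \cite{Hi} proved cutoff, with a bounded window, for transvections in $\mathrm{SL}_n(\mathbb F_q)$. These works determine the location of the cutoff, which ours does not.

The product condition is known to characterize cutoff in $L^p$, $p>1$, for reversible chains \cite{CS}. In total variation it does so for birth and death chains \cite{DLP}, for trees \cite{BHP} and for non-negatively curved diffusions \cite{Sa25}. Class walks are non-negatively curved. Salez's entropic method \cite{Sa24}, as sharpened by Pedrotti and Salez \cite{PS25}, therefore gives cutoff in continuous time for a symmetric class $C$ when $\mix\gg\rel\log|C|$. That condition fails both for transpositions and for transvections.

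Blachar, Hermon and Salez \cite{BHS} recently proved that the product condition suffices on abelian groups when $\mu_*\mix$ is bounded away from $0$. On abelian groups their hypothesis is slightly weaker than that of Theorem \ref{thm:central}. Hermon, Huang and Salez \cite{HHS} reduced cutoff on nilpotent groups to the abelianization, under a condition on the degree and without assuming that $\mu$ is central.

Closest to our method is the work of Pedrotti and Salez \cite{PS26}. To them is due the principle that a Poincar\'e inequality for the law at time $t$ bounds the window, and Section \ref{sec:window} is a discrete-time form of that principle. The usual source of such an inequality is a positive lower bound on the Bakry--\'Emery curvature. For transpositions this curvature is of order $n^{-2}$ \cite{KKRT}, whereas the spectral gap is of order $n^{-1}$, so a different source is needed here. In Section \ref{sec:lower} we use Wilson's eigenfunction method \cite{Wi} and the commutator lemma from the Bieberbach--Frobenius proof of Jordan's theorem (\cite{CR}, \S36). The balance of two terms at the end of Section \ref{sec:several} parallels the one in \cite{Sa25}.

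\subsection{An overview of the proof}

Both parts of Theorem \ref{thm:class} come from the action of the walk on its own steps by conjugation.

For \eqref{eq:window} we use the identity
\begin{equation}\label{eq:braid}
\xi\eta=\eta\,(\eta^{-1}\xi\eta).
\end{equation}
It moves a step one place to the right, preserving both the product and the joint law of the steps. The step which is moved gets conjugated by an independent step, and this random conjugation has spectral gap at least $1/\rel$ on the class. We deduce that, for any function $F$, each step contributes to $\Var F(X_t)$ at least $1+1/(2\rel)$ times as much as the preceding step. So only the last $O(\rel)$ steps matter, and $\mu_t$ satisfies a Poincar\'e inequality with constant $3\rel$ for every $t$. It follows that a suitable measure $v_t\in(0,1]$ of the overlap between $\mu_t$ and $\pi_t$ grows logistically:
\begin{equation}\label{eq:logistic}
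v_t-v_{t-1}\ge\frac{v_t(1-v_t)}{3\rel}.
\end{equation}

For \eqref{eq:automatic}, consider a representation attaining $\lambda$. In it a step is within mean square distance $O(1/\rel)$ of a scalar, so two independent steps commute up to a mean square error $O(1/\rel^2)$. On the other hand, the generators of a finite irreducible linear group of small degree $m\ge2$ cannot all be close to scalars. Hence the fluctuation of a step must be spread over order $\rel$ orthogonal directions at least. The normalized character is then concentrated at scale $\rel^{-1/2}$, and it distinguishes $\mu_t$ from $\pi_t$ for order $\rel\log\rel$ steps.

\section{The exchange inequality and applications}\label{sec:exchange}

In this section we prove the variance estimates behind all three theorems. We begin with notation and a spectral lemma, whose proof is deferred to the end of the section.

\begin{definition}
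Let $\nu$ be a central probability measure on $G$ and let $\xi$ have law $\nu$. For $\varphi:G\to\R$ set
\[
P_\nu\varphi(x):=\E\,\varphi(x\xi),\qquad V_\nu\varphi(x):=\Var\varphi(x\xi).
\]
We write $P,V$ when $\nu=\mu$, and $P_C,V_C$ when $\nu$ is uniform on a class $C$. For a function $h$ on $S$, we write $\bar h(a)$ for the average of $h$ over the class of $a$.
\end{definition}

The operators $P_\nu$ commute with one another. We write $\omega(\varphi)$ for the integral of $\varphi$ against a measure $\omega$.

\begin{lemma}\label{lem:spectral}
\begin{itemize}
\item[(i)] $\Var_{\pi_t}(P\varphi)\le\lambda^2\Var_{\pi_{t+1}}\varphi$ for all $\varphi:G\to\R$ and $t\ge0$.
\item[(ii)] If $h:S\to\mathbb C$ is invariant under conjugation by $H$, then $h=\bar h$.
\item[(iii)] If $\xi,\eta$ are independent with law $\mu$, then for all $h:S\to\R$,
\[
\E\big(h(\xi)-h(\eta^{-1}\xi\eta)\big)^2\ge\frac2{\rel}\,\E\big(h(\xi)-\bar h(\xi)\big)^2 .
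\]
\end{itemize}
\end{lemma}

Jensen's inequality and commutativity give $P_{\nu'}V_\nu\varphi\ge V_\nu P_{\nu'}\varphi$. Our main tool is the following improvement, which comes from \eqref{eq:braid}.

\begin{theorem}[Exchange inequality]\label{thm:exchange}
Let $\xi$ and $\eta$ be independent, with central laws $\nu$ and $\nu'$. Let $\varphi:G\to\R$, let $x\in G$, and put $h(a):=P_{\nu'}\varphi(xa)$. Then
\begin{equation}\label{eq:exchange}
P_{\nu'}V_\nu\varphi(x)\ge V_\nu P_{\nu'}\varphi(x)+\frac14\,\E\big(h(\xi)-h(\eta^{-1}\xi\eta)\big)^2 .
\end{equation}
\end{theorem}

\begin{proof}
After translating $\varphi$ and subtracting a constant, we may assume that $x=e$ and $\E\varphi(\xi\eta)=0$. By centrality,
\[
h(a)=\E\varphi(a\eta)=\E\varphi(\eta a),\qquad k(b):=\E\varphi(b\xi)=\E\varphi(\xi b).
\]
Define
\[
R(a,b):=\varphi(ab)-h(a)-k(b),\qquad R'(a,b):=\varphi(ba)-h(a)-k(b).
\]
Each of $R(\xi,\eta)$ and $R'(\xi,\eta)$ has conditional mean zero given $\xi$, and also given $\eta$. Therefore
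\[
\E\varphi(\xi\eta)^2=\E h(\xi)^2+\E k(\eta)^2+\E R(\xi,\eta)^2,
\]
and the same identity holds for $\varphi(\eta\xi)$ and $R'$. Since $\xi\eta$ and $\eta\xi$ have the same law, $R(\xi,\eta)$ and $R'(\xi,\eta)$ have the same second moment. Call it $M$. Then
\[
P_{\nu'}V_\nu\varphi(e)=\E\big(\varphi(\eta\xi)-k(\eta)\big)^2=\E h(\xi)^2+M=V_\nu P_{\nu'}\varphi(e)+M .
\]
Now let $\xi':=\eta^{-1}\xi\eta$. The pair $(\xi',\eta)$ has the same law as $(\xi,\eta)$, and \eqref{eq:braid} gives
\[
h(\xi')-h(\xi)=R(\xi,\eta)-R'(\xi',\eta).
\]
Hence $\E(h(\xi')-h(\xi))^2\le4M$.
\end{proof}

\begin{corollary}\label{cor:poincare}
Let $F:G\to\R$ and $t\ge1$. For $1\le s\le t$ put
\[
c_s:=\sum_{C\subset S}\mu(C)\,\mu_{s-1}\Big(\big((P_C-P)P^{t-s}F\big)^2\Big),
\]
where the sum is over conjugacy classes. Then
\begin{equation}\label{eq:poincare}
\Var_{\mu_t}F\le3\rel\,\mu_{t-1}(VF)+\sum_{s=1}^tc_s .
\end{equation}
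For a class walk all the $c_s$ vanish.
\end{corollary}

\begin{proof}
Let $\varphi_s:=P^{t-s}F$ and $a_s:=\mu_{s-1}(V\varphi_s)$. As $(\varphi_s(X_s))_{s=0}^t$ is a martingale, $\Var_{\mu_t}F=\sum_{s=1}^ta_s$. Conditioning on the class of $\xi_s$ gives $a_s=b_s+c_s$, where
\[
b_s:=\E\Var\big(\varphi_s(X_s)\,\big|\,X_{s-1},\text{ the class of }\xi_s\big).
\]
Let $s<t$. Apply \eqref{eq:exchange} with $\nu=\nu'=\mu$ and $\varphi=\varphi_{s+1}$, so that $h(a)=\varphi_s(xa)$. Bound the last term by Lemma \ref{lem:spectral}(iii) and integrate $x$ against $\mu_{s-1}$. This yields
\[
a_{s+1}\ge a_s+\frac{b_s}{2\rel}.
\]
Thus $\sum_{s<t}b_s\le2\rel a_t$. Since $b_t\le a_t=\mu_{t-1}(VF)$ and $\rel\ge1$, we obtain \eqref{eq:poincare}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:spectral}}

By Schur's lemma, $\sum_g\mu(g)\rho(g)=\hat\mu(\chi)I$ for an irreducible representation $\rho$ with character $\chi$. So this operator has norm at most $\lambda$ in every unitary representation which has no nonzero $H$-fixed vector.

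For (i), subtract $\pi_{t+1}(\varphi)$ from $\varphi$, and then set $\varphi$ to zero outside the support of $\pi_{t+1}$. The result is orthogonal to all $H$-fixed vectors of the right regular representation. Its image under $P$ vanishes outside the support of $\pi_t$, and (i) follows.

For (ii), let $a\in S$ and $g\in G$. As $aH$ generates $G/H$, we can write $g=a^jy$ with $y\in H$. Then $g^{-1}ag=y^{-1}ay$, so $h(g^{-1}ag)=h(a)$.

For (iii), note that $G$ acts unitarily on $L^2(S,\mu)$ by conjugation. The function $h_0:=h-\bar h$ lies in the orthogonal complement of the class functions, which by (ii) has no nonzero $H$-fixed vector. The left side of (iii) is unchanged when $h$ is replaced by $h_0$, so it is at least $2(1-\lambda)\E h_0(\xi)^2$. \qed

\section{The window of a class walk}\label{sec:window}

In this section we deduce \eqref{eq:window} from Corollary \ref{cor:poincare}. For probability measures $\omega,\omega'$ on $G$, define their \emph{\textbf{overlap}} by
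\[
v(\omega,\omega'):=\sum_x\frac{2\omega(x)\omega'(x)}{\omega(x)+\omega'(x)}=1-\frac12\sum_x\frac{(\omega(x)-\omega'(x))^2}{\omega(x)+\omega'(x)},
\]
where $0/0:=0$. Put $v_t:=v(\mu_t,\pi_t)>0$. The second expression and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:compare}
d(t)^2\le1-v_t\le d(t).
\end{equation}

\begin{lemma}\label{lem:overlap}
Let $\nu$ be central, let $v:=v(\omega P_\nu,\omega'P_\nu)$, and let $F:=\omega'P_\nu/(\omega P_\nu+\omega'P_\nu)$. Then
\begin{align}
v(1-v)&=2\Var_{\omega P_\nu}F+2\Var_{\omega'P_\nu}F,\label{eq:var}\\
v-v(\omega,\omega')&\ge2\,\omega(V_\nu F)+2\,\omega'(V_\nu F).\label{eq:gain}
\end{align}
\end{lemma}

\begin{proof}
Minimizing separately at each point shows that
\begin{equation}\label{eq:variational}
\tfrac12v(\omega,\omega')=\min_\varphi\big\{\omega(\varphi^2)+\omega'((1-\varphi)^2)\big\},
\end{equation}
with a minimizer $\omega'/(\omega+\omega')$. Applied to the pair $(\omega P_\nu,\omega'P_\nu)$, this gives
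\begin{equation}\label{eq:attained}
v/2=\omega P_\nu(F^2)+\omega'P_\nu((1-F)^2).
\end{equation}
Also $\omega P_\nu(F)=\omega'P_\nu(1-F)=v/2$, and \eqref{eq:var} follows. The right side of \eqref{eq:attained} equals
\[
\omega\big((P_\nu F)^2\big)+\omega'\big((1-P_\nu F)^2\big)+\omega(V_\nu F)+\omega'(V_\nu F).
\]
Taking $\varphi=P_\nu F$ in \eqref{eq:variational} proves \eqref{eq:gain}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:window}]
Let $t\ge1$, and apply Lemma \ref{lem:overlap} with $(\omega,\omega',\nu)=(\mu_{t-1},\pi_{t-1},\mu)$. Put $\kappa:=1/(3\rel)$. Corollary \ref{cor:poincare} gives $\mu_{t-1}(VF)\ge\kappa\Var_{\mu_t}F$. Lemma \ref{lem:spectral}(i) gives
\[
\pi_{t-1}(VF)=\Var_{\pi_t}F-\Var_{\pi_{t-1}}(PF)\ge(1-\lambda^2)\Var_{\pi_t}F\ge\kappa\Var_{\pi_t}F .
\]
Together with \eqref{eq:var} and \eqref{eq:gain}, these prove \eqref{eq:logistic}. Consequently,
\[
\frac{1-v_{t-1}}{v_{t-1}}\ge\frac{1-v_t}{v_t}\cdot\frac{1+\kappa v_t}{1+\kappa v_t-\kappa}\ge(1+\kappa)\,\frac{1-v_t}{v_t}.
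\]
We have $\log(1+\kappa)\ge\kappa/(1+\kappa)\ge1/(4\rel)$. Iterating and using \eqref{eq:compare}, we get
\begin{equation}\label{eq:tails}
\frac{d(t+s)^2}{1-d(t+s)^2}\le e^{-s/(4\rel)}\,\frac{d(t)}{1-d(t)}\qquad\text{for all }s,t\ge0 .
\end{equation}
If $t=\mix(1-\epsilon)$ and $s\ge12\rel\log(1/\epsilon)$, the right side is at most $\epsilon^2$. Hence $d(t+s)\le\epsilon$.
\end{proof}

\begin{remark}
By \eqref{eq:tails}, both $d(\mix+s)$ and $1-d(\mix-s)$ decay exponentially in $s/\rel$.
\end{remark}

\section{An inequality relating $\mix$ and $\rel$}\label{sec:lower}

In this section we prove Proposition \ref{prop:lower} and complete the proof of Theorem \ref{thm:class}. The finiteness of $G$ is essential here: rotations by a small fixed angle in $\mathrm{SO}(3)$ approximate Brownian motion, and have $\mix$ of order $\rel$. Finiteness enters through the following lemma, proved at the end of the section.

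\begin{lemma}\label{lem:jordan}
Let $\chi'$ be an irreducible character of degree $m$ whose kernel does not contain $H$. Then $m\,(1-\re\hat\mu(\chi'))\ge1/(8\tau)$.
\end{lemma}

\begin{lemma}\label{lem:concentration}
Let $\rho$ be an irreducible unitary representation of degree $D\ge2$. Put $\psi:=D^{-1}\tr\rho$ and $\delta:=1-\E|\psi(\xi_1)|^2$. Then $\delta>0$, and for all $t\ge0$,
\begin{equation}\label{eq:concentration}
\E\Big|\psi(X_t)-\prod_{i=1}^t\psi(\xi_i)\Big|^2\le16\tau\delta\qquad\text{and}\qquad\pi_t(|\psi|^2)\le16\tau\delta .
\end{equation}
\end{lemma}

\begin{proof}
If $\delta=0$, then $S$ acts by scalars, which is impossible since $S$ generates $G$ and $D\ge2$.

Give the space of $D\times D$ matrices the inner product $\langle A,B\rangle:=D^{-1}\tr(AB^*)$. The group acts on it unitarily by $g\cdot B:=\rho(g)B\rho(g)^{-1}$. Set
\[
A_a:=\rho(a)-\psi(a)I,\qquad\text{so that}\qquad g\cdot A_a=A_{gag^{-1}} .
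\]
By Schur's lemma, the average of $\rho$ over the class of $a$ is $\psi(a)I$. Hence $A_a$ has average zero over each class. For the same reason, if $\xi,\eta$ are independent with law $\mu$, then $\E A_\xi^*A_\xi=\E A_\xi A_\xi^*=\delta I$. By independence, $\E\|A_\eta A_\xi\|^2=\delta^2$. Scalars do not affect commutators, so
\begin{equation}\label{eq:commutator}
\E\|\eta\cdot A_\xi-A_\xi\|^2=\E\|A_\eta A_\xi-A_\xi A_\eta\|^2\le4\delta^2 .
\end{equation}

Consider the covariance operator $\Sigma B:=\E[\langle B,A_\xi\rangle A_\xi]$. It is positive semidefinite and commutes with the action of $G$. Its trace is $\delta$, so its largest eigenvalue $\sigma$ is positive. We claim that
\begin{equation}\label{eq:sigma}
\sigma\le16\tau\delta^2 .
\end{equation}
Choose an irreducible $G$-invariant subspace $W$ of the $\sigma$-eigenspace. Let $m$ be its dimension, $\chi'$ its character and $\Pi$ the orthogonal projection onto it. The map sending $B\in W$ to the function $a\mapsto\langle B,A_a\rangle$ on $S$ is equivariant. It is injective, because $\E|\langle B,A_\xi\rangle|^2=\sigma\|B\|^2$. Its image consists of functions with zero class averages. By Lemma \ref{lem:spectral}(ii), $H$ therefore acts nontrivially on $W$. Since $\E\|\Pi A_\xi\|^2=m\sigma$, Lemma \ref{lem:jordan} gives
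\[
\E\|\eta\cdot A_\xi-A_\xi\|^2\ge\E\|\eta\cdot\Pi A_\xi-\Pi A_\xi\|^2=2\big(1-\re\hat\mu(\chi')\big)m\sigma\ge\frac{\sigma}{4\tau}.
\]
Comparing with \eqref{eq:commutator} proves \eqref{eq:sigma}.

Now let $Z_t:=\psi(X_t)-\prod_{i\le t}\psi(\xi_i)$. Then $Z_0=0$ and
\[
Z_t=\psi(\xi_t)Z_{t-1}+\big\langle A_{\xi_t},\rho(X_{t-1})^*\big\rangle .
\]
Given $\xi_1,\ldots,\xi_{t-1}$ and the class of $\xi_t$, the first term is determined and the second has mean zero. Unitary matrices have norm one, so the second term has second moment at most $\sigma$. Thus $\E|Z_t|^2\le(1-\delta)\E|Z_{t-1}|^2+\sigma$. By induction $\E|Z_t|^2\le\sigma/\delta\le16\tau\delta$, which is the first bound in \eqref{eq:concentration}.

For the second, apply the first at times $t+j|G/H|$ and let $j\to\infty$. The law of the walk tends to $\pi_t$, and the product tends to $0$ in $L^2$ because $\delta>0$.
\end{proof}

\subsection{Proofs of Proposition \ref{prop:lower} and Theorem \ref{thm:class}}

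\begin{proof}[Proof of Proposition \ref{prop:lower}]
We may assume that $\rel>1024\tau$. In particular $\rel>\tab$, so $\lambda$ is attained by a representation $\rho$ of degree at least two. In the notation of Lemma \ref{lem:concentration} we have $|\E\psi(\xi_1)|=\lambda$, and so
\[
\delta\le1-\lambda^2\le2/\rel\qquad\text{and}\qquad\E\big(1-|\psi(\xi_1)|\big)\le1/\rel .
\]
Every class in $S$ has mass at least $1/\tau$. Hence $|\psi|\ge1-\tau/\rel\ge1/2$ on $S$, and there $-\log|\psi|\le2(1-|\psi|)$.

Let $t:=\mix$ and $b:=e^{-4t/\rel}$. By Markov's inequality, $\prod_{i\le t}|\psi(\xi_i)|\ge b$ with probability at least $1/2$. Let $E:=\{x:|\psi(x)|\ge b/2\}$. By \eqref{eq:concentration} and Chebyshev's inequality,
\[
\frac14\ge d(t)\ge\mu_t(E)-\pi_t(E)\ge\frac12-\frac{128\tau\delta}{b^2}\ge\frac12-\frac{256\tau}{\rel}\,e^{8t/\rel}.
\]
Rearranging gives \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
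It remains to prove \eqref{eq:automatic}. A class walk has $\mu_*=1$ and $H=[G,G]$, so $\tau=1$. Also $\mix\ge1$. If $\rel\le\max\{1024^2,\sqrt{1+\mix}\}$, then \eqref{eq:automatic} is immediate. Otherwise \eqref{eq:lower} gives
\[
\mix\ge\tfrac1{16}\rel\log\rel\ge\tfrac1{32}\rel\log(1+\mix). \qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{lem:jordan}}

We use the following classical fact, in which $\|\cdot\|$ is the operator norm. \emph{If $A$ and $B$ belong to a finite group of unitary matrices and $\|A-I\|,\|B-I\|<1/2$, then $A$ and $B$ commute.}

To recall its proof, let $B_0:=B$ and $B_{j+1}:=AB_jA^{-1}B_j^{-1}$. Then $\|B_{j+1}-I\|\le2\|A-I\|\,\|B_j-I\|$. So all the $B_j$ are within $1/2$ of $I$, and by finiteness $B_j=I$ for large $j$. Suppose that $B_{j+2}=I$. Then $A$ commutes with $B_jAB_j^{-1}$. For each eigenspace $E$ of $A$, the space $B_jE$ is therefore spanned by eigenvectors of $A$. Such an eigenvector $B_jy$, with $y\in E$, is not orthogonal to $y$, and hence lies in $E$. Thus $B_j$ preserves every eigenspace of $A$, that is, $B_{j+1}=I$. Descending induction gives $B_1=I$.

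We now prove the lemma. If $m=1$, then $1-\re\hat\mu(\chi')\ge1/\tab$. Let $m\ge2$, and let $\rho'$ be a unitary representation with character $\chi'$. Suppose that $m-|\chi'(a)|<1/8$ for all $a\in S$. Choose roots of unity $\zeta_a$ with $m-\re(\zeta_a\chi'(a))<1/8$. Bounding the operator norm by the Hilbert--Schmidt norm,
\[
\|\zeta_a\rho'(a)-I\|^2\le2\big(m-\re(\zeta_a\chi'(a))\big)<1/4 .
\]
The matrices $\zeta_a\rho'(a)$ generate a finite group, so they commute. Then $\rho'(G)$ is abelian, a contradiction. Hence $m-|\chi'|\ge1/8$ on some class in $S$, and
\[
m\big(1-\re\hat\mu(\chi')\big)=\sum_a\mu(a)\big(m-\re\chi'(a)\big)\ge\mu_*/8 .
\]
This proves the lemma. \qed

\section{Walks with several classes}\label{sec:several}

In this section we prove Proposition \ref{prop:window} and Theorem \ref{thm:central}. We must now control the terms $c_s$ in \eqref{eq:poincare}, which record the effect of the class of a step. To do so we apply \eqref{eq:poincare} to a slowly varying function of the density. Steps which change the density by a bounded factor then have little effect. The remaining steps are rare, and we handle them by noting that one extra use of a frequent class is hard to detect.

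Fix $0<\alpha\le1/2$. On the support of $\pi_t$ define
\[
f_t:=\frac{\mu_t}{\pi_t},\qquad r_t:=\frac1{1+f_t},\qquad F_t:=r_t^\alpha,
\]
and set $F_t:=0$ elsewhere. Let $U_t:=(\mu_t+\pi_t)(F_t)$ and $\Delta_t:=U_t-U_{t-1}$. Since $r_t\le F_t\le1$, we have $1\le U_t\le2$.

\begin{lemma}\label{lem:split}
For $t\ge1$ we have $\Delta_t\ge0$, and we can write $F_t(X_t)-F_{t-1}(X_{t-1})=Y+J$ with
\[
\E Y^2\le64\alpha\Delta_t,\qquad\E|J|\le64\Delta_t,\qquad\E(Y+J)^2\le64\Delta_t .
\]
\end{lemma}

\begin{proof}
For $z>0$ let $\beta(z):=1+\alpha(z-1)-z^\alpha\ge0$. On $[1/2,2]$ we have $\beta''\ge\alpha/8$, so that $\beta(z)\ge\alpha(z-1)^2/16$. On the same interval $|1-z^\alpha|\le2\alpha|z-1|$. This gives the first of the bounds
\begin{equation}\label{eq:beta}
(1-z^\alpha)^2\le64\alpha\beta(z)\ \text{ for }z\in[\tfrac12,2],\qquad|1-z^\alpha|\le64\beta(z)\ \text{ for }z\notin(\tfrac12,2).
\end{equation}
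It also gives the second at $z=1/2$ and $z=2$. The second then holds on its whole range, because $\beta$ is a convex function of $z^\alpha$ which vanishes at $z^\alpha=1$.

For $x$ in the support of $\pi_{t-1}$ and $a\in S$, put $r:=r_{t-1}(x)$, $r':=r_t(xa)$ and
\[
B(x,a):=(r')^\alpha\beta(r/r')=(r')^\alpha-r^\alpha+\alpha(r')^{\alpha-1}(r-r').
\]
Sum this with the weights $(\mu_{t-1}+\pi_{t-1})(x)\mu(a)$. For each $y$, the weighted sum of $r-r'$ over the pairs with $xa=y$ is $\pi_t(y)-\pi_t(y)=0$. So the last term contributes nothing, and the total is $\Delta_t$. As $B\ge0$, it follows that $0\le\E B(X_{t-1},\xi_t)\le\Delta_t$.

At $(x,a)=(X_{t-1},\xi_t)$, the increment in the statement equals $(r')^\alpha(1-(r/r')^\alpha)$. Let $Y$ be its restriction to the event $r/r'\in[1/2,2]$, and let $J$ be its restriction to the complement. By \eqref{eq:beta} and $r'\le1$, we have $Y^2\le64\alpha B$ and $|J|\le64B$. Since $YJ=0$ and $|J|\le1$, also $(Y+J)^2\le64B$.
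\end{proof}

\begin{lemma}\label{lem:several}
For $t\ge1$,
\[
\Var_{\mu_t}F_t\le64\Big(3\rel+\alpha t+2\sqrt{t/\mu_*}\Big)\Delta_t .
\]
\end{lemma}

\begin{proof}
We apply Corollary \ref{cor:poincare} to $F:=F_t$. By Lemma \ref{lem:split}, $\mu_{t-1}(VF)\le\E(Y+J)^2\le64\Delta_t$.

Fix $1\le s\le t$ and put $m:=t-s+1$. Let $C\subset S$ be a class, let $p:=\mu(C)$, and let $N$ be the number of $i\le m$ with $\xi_i\in C$. As $P_C$ commutes with $P$, we have $\E[F(xX_m)N]=mp\,P_CP^{m-1}F(x)$. Since $0\le F\le1$ and $\Var N\le mp$,
\begin{equation}\label{eq:binomial}
\big|(P_C-P)P^{m-1}F(x)\big|=\frac{|\Cov(F(xX_m),N)|}{mp}\le\frac1{2\sqrt{m\mu_*}} .
\end{equation}
Let $\mathcal C$ be the class of the \emph{last} step $\xi_t$. Using commutativity again,
\[
Q:=(P_{\mathcal C}-P)P^{t-s}F(X_{s-1})=\E[F(X_t)\mid X_{s-1},\mathcal C]-\E[F(X_t)\mid X_{s-1}].
\]
Hence $c_s=\E Q^2=\E[QF(X_t)]$. Moreover $Q$ has mean zero given $\xi_1,\ldots,\xi_{t-1}$, so it is orthogonal to $F_{t-1}(X_{t-1})$. By \eqref{eq:binomial},
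\[
c_s=\E[Q(Y+J)]\le\frac{c_s}2+\frac{\E Y^2}2+\frac{\E|J|}{2\sqrt{m\mu_*}} .
\]
Thus $c_s\le64\Delta_t(\alpha+(m\mu_*)^{-1/2})$. Summing over $1\le m\le t$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:window}]
Let $T_0:=\mix(1-\epsilon)$ and $T:=\mix(\epsilon)$. By \eqref{eq:standard}, it suffices to prove \eqref{eq:window2} with $T$ in place of $\mix$. As $w(\epsilon)\le T$, we may assume that $\rel\le T$. Choose
\[
\alpha:=\min\Big\{\frac1{\log_2(3/\epsilon)},\sqrt{\frac{\rel}{T}}\Big\},\qquad s:=\Big\lceil\rel\Big(\frac1\alpha+\log\frac1\epsilon\Big)\Big\rceil .
\]
We claim that
\begin{equation}\label{eq:twolevels}
\mu_t(F_t\ge1/2)\ge\epsilon/2\quad\text{and}\quad\mu_t(F_t\le1/4)\ge\epsilon/2\qquad\text{whenever }T_0\le t<T-s .
\end{equation}
Since $t\ge T_0$, we have $\sum_x\min\{\mu_t(x),\pi_t(x)\}\ge\epsilon$. Also $\pi_t(f_t>2/\epsilon)\le\epsilon/2$. Hence $\mu_t(f_t\le2/\epsilon)\ge\epsilon/2$, and on this set $F_t\ge(\epsilon/3)^\alpha\ge1/2$.

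Suppose that the second bound in \eqref{eq:twolevels} fails. The function $g:=f_t1_{\{F_t>1/4\}}$ is at most $4^{1/\alpha}$ and has $\pi_t$-mean in $[1-\epsilon/2,1]$. So $\Var_{\pi_t}g\le4^{1/\alpha}$. By Lemma \ref{lem:spectral}(i), every $E\subset G$ satisfies
\[
\mu_{t+s}(E)-\pi_{t+s}(E)\le\frac\epsilon2+\Cov_{\pi_t}(g,P^s1_E)\le\frac\epsilon2+\frac12\,2^{1/\alpha}\lambda^s\le\epsilon .
\]
This contradicts $t+s<T$, and \eqref{eq:twolevels} is proved.

For $t$ as in \eqref{eq:twolevels} we get $\Var_{\mu_t}F_t\ge\epsilon^2/64$. The $\Delta_t$ are non-negative and their sum is at most $1$. Summing Lemma \ref{lem:several} over those $t\ge1$ therefore gives
\[
T-T_0\le s+1+\frac{64^2}{\epsilon^2}\Big(3\rel+\alpha T+2\sqrt{T/\mu_*}\Big).
\]
Each of $s+1$, $\rel$ and $\alpha T$ is at most $\sqrt{\rel T}$ times a constant depending on $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:central}]
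Fact \ref{fact:necessary} shows that 1) implies 2), and Proposition \ref{prop:window} gives the converse. As $\tab\le\rel$, 2) implies 3). Assume 3), so that $\tau=o(\mix)$. If $\rel/\mix$ were bounded away from $0$ along a subsequence, then $\rel/\tau\to\infty$ along it. Proposition \ref{prop:lower} would give $\mix/\rel\to\infty$, a contradiction. Finally, a perfect group has $\tab=1$.
\end{proof}

\section{Products of different classes}

In this section we prove Theorem \ref{thm:products}. Write $P_i:=P_{C_i}$ and $V_i:=V_{C_i}$. Let $\pi$ be uniform on $G$, let $\mu_t$ be the law of $\xi_1\cdots\xi_t$, and let $v_t:=v(\mu_t,\pi)$.

Conjugation is transitive on $C_i$, so the mean zero functions on $C_i$ contain no trivial subrepresentation. As in Lemma \ref{lem:spectral}(iii), it follows that $\E(h(\xi_i)-h(\xi_j^{-1}\xi_i\xi_j))^2\ge2\gamma\Var h(\xi_i)$ for $i\ne j$. Theorem \ref{thm:exchange} now gives the pointwise bound
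\[
V_iP_j\varphi\le\theta\,P_jV_i\varphi,\qquad\text{where }\theta:=(1+\gamma/2)^{-1}.
\]
Fix $t\ge1$ and let $F:=\pi/(\mu_t+\pi)$. Let $\omega_i$ be the law of the product $\xi_1\cdots\xi_t$ with the $i$-th factor omitted. The martingale decomposition and repeated use of the last bound give
\[
\Var_{\mu_t}F=\sum_{i=1}^t\mu_{i-1}(V_iP_{i+1}\cdots P_tF)\le\sum_{i=1}^t\theta^{t-i}\omega_i(V_iF).
\]
By commutativity $\omega_iP_i=\mu_t$. By \eqref{eq:gain}, further steps never decrease the overlap, so $v(\omega_i,\pi)\ge v_{i-1}$. Another application of \eqref{eq:gain} yields $2\omega_i(V_iF)\le v_t-v_{i-1}$. Similarly, $2\gamma\Var_\pi F\le2\pi(V_tF)\le v_t-v_{t-1}$. Hence by \eqref{eq:var},
\[
v_t(1-v_t)\le\sum_{j=1}^t\theta^{j-1}(v_t-v_{t-j})+\gamma^{-1}(v_t-v_{t-1}).
\]
Since $\sum_{t\ge j}(v_t-v_{t-j})\le j$, we conclude that
\[
\sum_{t\ge1}v_t(1-v_t)\le(1-\theta)^{-2}+\gamma^{-1}\le10\gamma^{-2}.
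\]
If $\epsilon<d(t)\le1-\epsilon$, then $v_t(1-v_t)\ge\epsilon^2/2$ by \eqref{eq:compare}. So there are at most $20(\epsilon\gamma)^{-2}$ such times $t\ge1$. \qed

\section{Examples}

\subsection{Sharpness of Theorem \ref{thm:central}}

The following is a version of Pak's example in which the rare jump belongs to a single class.

\begin{example}\label{ex:rare}
Let $G=S_n$ and $p:=1/(n\log n)$. Let $\mu$ give mass $1/2$ to the identity, $1/2-p$ to the class of transpositions and $p$ to the class of $n$-cycles. Then the product condition holds and $\mu_*\mix$ is bounded away from $0$, but there is no cutoff.
\end{example}

\begin{proof}
The characters of $S_n$ are real, and the nontrivial character ratios at a transposition are at most $1-2/(n-1)$ \cite{DS}. As the walk is lazy, $\rel=O(n)$.

At time $t=\lfloor\frac12n\log n\rfloor$, with probability $e^{-1/2}+o(1)$ no $n$-cycle has been used. On this event about $\frac14n\log n$ transpositions have been used, and the number of points which none of them moves tends to infinity in probability. A uniform permutation has one fixed point on average. So $d(t)\ge e^{-1/2}-o(1)$, and $\mix\ge\frac12n\log n$ for large $n$. This gives the first two assertions.

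At an $n$-cycle, the hook characters, which have degrees $\binom{n-1}k$, take the values $\pm1$, and all other irreducible characters vanish. By Plancherel's formula, the squared total variation distance of a product of two independent uniform $n$-cycles from the uniform law on $A_n$ is at most $\sum_{k=1}^{n-2}\binom{n-1}k^{-2}=o(1)$. By time $t'=\lfloor\frac14n\log n\rfloor$, at least two $n$-cycles have been used with probability bounded away from $0$. On this event, given the classes of all the steps, $X_{t'}$ is within $o(1)$ of the uniform law on a coset of $A_n$. So $d(t')$ is bounded away from $1$, which rules out cutoff.
\end{proof}

\subsection{Orbits of automorphisms}

The last example shows that a central step distribution and a transitive symmetry among the generators do not suffice for cutoff. Theorem \ref{thm:class} depends on the symmetry being inner.

\begin{example}\label{ex:outer}
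Let $q>4^n$ be prime, and let $G$ be the additive group of functions from $\{0,1\}^n$ to $\Z/q\Z$. Let $\mu$ be uniform on the set $S$ of functions whose support is exactly one of the $2n$ facets $\{u:u_i=b\}$. Then $S$ is a single orbit of a group of automorphisms of $G$, and $\rel=O(1)$, but
\[
\lim_{n\to\infty}d(\lfloor s\sqrt n\rfloor)=e^{-s^2/4}\qquad\text{for all }s>0 .
\]
\end{example}

\begin{proof}
The symmetries of the cube, together with multiplication of individual coordinates by nonzero scalars, act transitively on $S$. For the character indexed by $y\in G\setminus\{0\}$, the value of $\hat\mu$ is the average over facets $A$ of $(-1/(q-1))^{|A\cap\operatorname{supp}y|}$. At least half of the facets meet the support of $y$. Hence $H=G$ and $\lambda\le1/2+1/(q-1)$.

Condition on the facets used up to time $t$. They cover the cube iff two of them are opposite. If they do, then the coordinates of $X_t$ are independent and each is within $1/q$ of uniform, so $X_t$ is within $2^n/q=o(1)$ of uniform. If they do not, then $X_t$ has a zero coordinate, an event of stationary probability at most $2^n/q$. Thus $d(t)$ is, up to $o(1)$, the probability that no two of the facets used are opposite. Each pair of steps uses opposite facets with probability $1/(2n)$, and the limit follows from the Poisson approximation in the birthday problem.
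\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} D.~Aldous and P.~Diaconis. Shuffling cards and stopping times. \emph{Amer. Math. Monthly} 93 (1986), 333--348.

\bibitem{BHP} R.~Basu, J.~Hermon and Y.~Peres. Characterization of cutoff for reversible Markov chains. \emph{Ann. Probab.} 45 (2017), 1448--1487.

\bibitem{BSZ} N.~Berestycki, O.~Schramm and O.~Zeitouni. Mixing times for random $k$-cycles and coalescence-fragmentation chains. \emph{Ann. Probab.} 39 (2011), 1815--1843.

\bibitem{BS} N.~Berestycki and B.~\c{S}eng\"ul. Cutoff for conjugacy-invariant random walks on the permutation group. \emph{Probab. Theory Related Fields} 173 (2019), 1197--1241.

\bibitem{BHS} G.~Blachar, J.~Hermon and J.~Salez. Cutoff on abelian groups. arXiv:2611.23180, 2026.

\bibitem{CS} G.-Y.~Chen and L.~Saloff-Coste. The cutoff phenomenon for ergodic Markov processes. \emph{Electron. J. Probab.} 13 (2008), 26--78.

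\bibitem{CR} C.~W.~Curtis and I.~Reiner. \emph{Representation Theory of Finite Groups and Associative Algebras}. Interscience, 1962.

\bibitem{D96} P.~Diaconis. The cutoff phenomenon in finite Markov chains. \emph{Proc. Nat. Acad. Sci. U.S.A.} 93 (1996), 1659--1664.

\bibitem{DS} P.~Diaconis and M.~Shahshahani. Generating a random permutation with random transpositions. \emph{Z. Wahrsch. Verw. Gebiete} 57 (1981), 159--179.

\bibitem{DLP} J.~Ding, E.~Lubetzky and Y.~Peres. Total variation cutoff in birth-and-death chains. \emph{Probab. Theory Related Fields} 146 (2010), 61--85.

\bibitem{Gl} D.~Gluck. Sharper character value estimates for groups of Lie type. \emph{J. Algebra} 174 (1995), 229--266.

\bibitem{HHS} J.~Hermon, X.~Huang and J.~Salez. Cutoff for random walks on nilpotent groups. arXiv:2610.35561, 2026.

\bibitem{Hi} M.~Hildebrand. Generating random elements in $\mathrm{SL}_n(\mathbb F_q)$ by random transvections. \emph{J. Algebraic Combin.} 1 (1992), 133--150.

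\bibitem{Ho} R.~Hough. The random $k$ cycle walk on the symmetric group. \emph{Probab. Theory Related Fields} 165 (2016), 447--482.

\bibitem{KKRT} B.~Klartag, G.~Kozma, P.~Ralli and P.~Tetali. Discrete curvature and abelian groups. \emph{Canad. J. Math.} 68 (2016), 655--674.

\bibitem{LP} D.~A.~Levin and Y.~Peres. \emph{Markov Chains and Mixing Times}, second edition, with contributions by E.~L.~Wilmer. American Mathematical Society, 2017.

\bibitem{OTT} S.~Olesker-Taylor, L.~Teyssier and P.~Th\'evenin. Sharp character bounds and cutoff for symmetric groups. Preprint, 2025.

\bibitem{PS25} F.~Pedrotti and J.~Salez. A new cutoff criterion for non-negatively curved chains. Preprint, 2025.

\bibitem{PS26} F.~Pedrotti and J.~Salez. The local product condition implies cutoff. arXiv:2607.05345, 2026.

\bibitem{P04} Y.~Peres. AIM research workshop on sharp thresholds for mixing times, 2004.

\bibitem{Sa24} J.~Salez. Cutoff for non-negatively curved Markov chains. \emph{J. Eur. Math. Soc.} 26 (2024). arXiv:2102.05597.

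\bibitem{Sa25} J.~Salez. Cutoff for non-negatively curved diffusions. Preprint, 2025.

\bibitem{T20} L.~Teyssier. Limit profile for random transpositions. \emph{Ann. Probab.} 48 (2020), 2323--2343.

\bibitem{Wi} D.~B.~Wilson. Mixing times of lozenge tiling and card shuffling Markov chains. \emph{Ann. Appl. Probab.} 14 (2004), 274--325.

\end{thebibliography}

\end{document}
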